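\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\imp}{\operatorname{imp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\pf}{\mathrm{perf}}
\newcommand{\Acris}{A_{\mathrm{cris}}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
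\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title[Special points in abelian schemes]{Special points and unlikely intersections in abelian schemes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the relative Manin--Mumford conjecture in characteristic $p$: a subvariety which generates an abelian scheme of relative dimension $g$ and has dense torsion points has dimension at least $g$, unless a non-zero quotient comes from a finite field. There is no assumption on the Newton polygon or on the orders of the torsion points, and the theorem extends to points of canonical height zero over function fields. We also prove the Zilber--Pink conjecture for flat subgroup schemes, away from the fibers with a factor over a finite field. For powers of a simple abelian scheme, we allow arbitrary subgroups of the fibers.
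\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study torsion points, points of height zero and unlikely intersections on subvarieties of abelian schemes in positive characteristic. We do so by comparing the monodromy of a $p$-divisible group on a variety with its monodromy along a dense family of curves.

\subsection{Background}

An abelian variety over a function field has two sources of points of canonical height zero: its torsion points and the points of its trace. Yamaki's geometric Bogomolov conjecture asserts that they account for all subvarieties with dense small points. In \cite{Ya}, he reduced it to nowhere degenerate abelian varieties with trivial trace, by studying subvarieties of abelian schemes over a constant base. The conjecture was then proved in characteristic $0$ in \cite{GH1,CGHX} and in all characteristics by Xie and Yuan \cite{XY}. See \cite{LLY} for uniform height gaps. The proof in \cite{XY} rests on the Manin--Mumford theorem, which in positive characteristic is due to Hrushovski \cite{Hr}, Pink--R\"ossler \cite{PR} and Scanlon \cite{Sc}.

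These theorems describe subvarieties of one abelian variety. The next question is what happens when the abelian variety moves. A torsion multisection of an abelian scheme of relative dimension $g$ has codimension $g$, so a subvariety of dimension less than $g$ should rarely meet one. In characteristic $p$ this needs a correction, because every point over a finite field is torsion. We show that, as in Yamaki's conjecture, constant quotients are the only correction needed.

\subsection{Notation and convention}

We fix a prime $p$ and put $\FF=\overline{\FF}_p$. Fields have characteristic $p$ unless we say otherwise, and $\sigma$ denotes the $p$-th power map. Varieties are integral. For subfields $E,C$ of a field, $\td(E/C)$ is the transcendence degree of $EC$ over $C$.

A \emph{pair} $\xx=(A,x)$ over an algebraically closed field is an abelian variety with a point. Let $A_x$ be the identity component of the Zariski closure of $\ZZ x$. The pair is \emph{generating} if $A_x=A$. Two pairs are \emph{isogenous} if a quasi-isogeny matches their points modulo torsion.

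Let $k\subset\KK$ be algebraically closed fields. Following \cite{Ya}, we call a point of an abelian variety over $\KK$ \emph{special} if it is the sum of a torsion point and the image of a $k$-point of the $\KK/k$-trace. If $k=\FF$, the special points are the torsion points. If $\KK$ is the algebraic closure of a function field over $k$, they are the points of canonical height zero.

\subsection{The relative conjectures and known results}\label{sect:setting}

Let $S$ be a variety over $\KK$, let $\mathcal A\to S$ be an abelian scheme of relative dimension $g$, and let $X\subset\mathcal A$ be a subvariety dominating $S$. The generic point of $X$ defines a pair $(A,x)$ over $\overline{\KK(X)}$. We say that $X$ \emph{generates} $\mathcal A$ if this pair is generating. Let $\mathcal A^{[>d]}$ be the set of points having a non-zero multiple in an abelian subscheme of codimension greater than $d$.

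Suppose that $X$ generates $\mathcal A$. In characteristic $0$, Pink \cite[Conjecture~6.1]{Pi} predicted that the points of $X$ lying in an algebraic subgroup of their fiber of codimension greater than $\dim X$ are not dense. The non-density of $X\cap\mathcal A^{[>\dim X]}$ is the Zilber--Pink conjecture for flat subgroup schemes. The case of torsion points is the relative Manin--Mumford conjecture. After work of Masser and Zannier beginning with \cite{MZ}, it was proved by Gao and Habegger \cite{GH2}. For flat subgroup schemes see \cite{BCGT}, and for the case where $S$ is a point see the proof announced in \cite{OAI}.

In characteristic $p$, the Manin--Mumford theorem covers torsion points when $S$ is a point. The recent preprint \cite{Gr} treats unlikely intersections for curves in tori and in products of modular curves. These results do not cover abelian schemes over a base of positive dimension.

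To state the correction, we say that a pair over $\overline{\KK(X)}$ \emph{comes from} a $k$-variety $\widetilde Y$ if it is isogenous to the pull-back of a pair over $k(\widetilde Y)$ by a dominant rational map $X'\dashrightarrow\widetilde Y\otimes_k\KK$, where $X'$ is a generically finite cover of $X$. We use the same words for abelian varieties.

\subsection{Results and ideas}

Our first result concerns special points.

\begin{Theorem}\label{thm:main1}
Assume that $X$ generates $\mathcal A$ and that special points are dense in $X$. Then there is an abelian subvariety $B\subset A$ such that $(A/B,\,x\bmod B)$ comes from a $k$-variety $\widetilde Y$ with
\[
\dim X\ \geq\ \dim B+\dim\widetilde Y .
\]
\end{Theorem}

When $S$ is a point, this says that $X$ is a special subvariety in the sense of \cite{Ya}. For $k=\FF$, it gives the relative Manin--Mumford conjecture.

\begin{Corollary}
Assume that $X$ generates $\mathcal A$ and that no quotient $(A/B,\,x\bmod B)$ with $B\neq A$ comes from an $\FF$-variety. If $\dim X<g$, then torsion points are not dense in $X$.
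\end{Corollary}

Our second result allows subgroups of positive dimension.

\begin{Theorem}\label{thm:main2}
Assume that $X$ generates $\mathcal A$. Let $X^\circ\subset X(\KK)$ be the set of points whose fiber has trivial $\KK/\FF$-trace.
\begin{enumerate}
\item The set $X^\circ\cap\mathcal A^{[>\dim X]}$ is not dense in $X$.
\item If $A$ is isogenous to a power of a simple abelian variety, then the points of $X^\circ$ which lie in an algebraic subgroup of their fiber of codimension greater than $\dim X$ are not dense in $X$.
\end{enumerate}
If no simple factor of $A$ comes from an $\FF$-variety, both statements hold with $X(\KK)$ in place of $X^\circ$.
\end{Theorem}

\begin{Remark}
The condition on the trace cannot simply be dropped, as any $X$ defined over $\FF$ with $\dim X<g$ shows. Neither can the hypothesis on $A$ in (2). Indeed, let $Y$ be a generating curve over $\FF_p$ in the third fiber power of a non-isotrivial elliptic scheme, and let $X=Y\times Y$. For $\KK\neq\FF$, the points $(y,\sigma^my)$ with $y\notin Y(\FF)$ are dense in $X$. They lie in graphs of isogenies, which have codimension $3$.

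We do not prove the version of Theorem~\ref{thm:main1} for points of small positive height, that is, the relative Bogomolov conjecture.
\end{Remark}

Here is the idea of the proofs. A $p$-divisible group over a separably closed field has a unipotent monodromy group, which measures how far its slope filtration is from being split. For a pair $(A,x)$, this group is larger than that of $A$ by an amount which records the subgroup generated by $x$ (Proposition~\ref{prop:kummer}). We view the given points of $X$ as curves in a variety of dimension $\dim X+1$, so that the monodromy drops along each of them. An ultraproduct of the curves gives a separably closed field, and an inequality of Ax--Schanuel type (Theorem~\ref{thm:ax}) bounds the drop by a transcendence degree.

This argument alone fails for $p$-power torsion. A curve of $p^e$-torsion points is typically very inseparable over the moduli space, so the abelian variety becomes constant in the limit and the relations are lost. We therefore sort the elements of the ultraproduct by their order of inseparability, which we call their scale, and move all scales to one place by non-standard powers of Frobenius (Proposition~\ref{prop:graded}). Different scales may then overlap. We deal with this by summing a minimal counterexample over a F\o lner set of Frobenius twists (Theorem~\ref{thm:key}).

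Several ideas are borrowed. The formal subgroup in Lemma~\ref{lem:abelian} is modeled on Ax \cite{Ax}; see \cite{Ko,Gr} for Ax--Schanuel statements in characteristic $p$. The passage from such statements to unlikely intersections by compactness is Zilber's \cite{Zi}, and the use of separably closed fields follows \cite{Hr}. Twisting coordinates by different powers of Frobenius occurs in \cite{BDP}. The main external input is D'Addezio's parabolicity theorem \cite{DA}. Its link with monodromy over a separable closure is due to D'Addezio and van Hoften \cite{DvH}, and our Kummer argument is close to Ambrosi's \cite{Am}.

\subsection{Organization}

In \S~\ref{sect:monodromy}, we define the monodromy and prove the inequality of Ax--Schanuel type. In \S~\ref{sect:pairs}, we compute the monodromy of pairs. In \S~\ref{sect:scales}, we introduce scales and prove the key inequality, from which Theorems~\ref{thm:main1} and~\ref{thm:main2} are deduced in \S~\ref{sect:application}. The appendix contains a lemma on automorphisms of fields, used in \S~\ref{sect:pairs}.

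\section{Monodromy over separably closed fields}\label{sect:monodromy}

This section attaches a nilpotent Lie algebra to a $p$-divisible group over a separably closed field, and bounds how much it can shrink when the field grows.

\subsection{Period matrices}

Put $L=W(\FF)[1/p]$. An \emph{isocrystal} is a finite-dimensional $L$-vector space $N$ with a bijective Frobenius-semilinear map $\varphi$. We write $N_{<0}$ for its part of negative slope, and $\deg N$ for \emph{minus} the sum of its slopes. By the Dieudonn\'e--Manin theorem, isocrystals are equivalent to $F$-isocrystals over any algebraically closed field. For a $p$-divisible group $G$ over a field, let $N(G)$ be the isocrystal corresponding to the dual of its contravariant Dieudonn\'e module over the algebraic closure. Its slopes lie in $[-1,0]$, and $\deg N(G)=\dim G$. Homomorphisms of fields act on these spaces semilinearly.

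We call a ring \emph{elementary} if it has the form
\[
R=P[w_1^{1/p^\infty},\dots,w_n^{1/p^\infty}]/(w_1,\dots,w_n)
\]
with $P$ perfect. Then $\Acris(R)$ is the $p$-adic completion of the free $W(P)$-module on the elements
\begin{equation}\label{eq:basis}
e_\alpha=\prod_j[w_j]^{\alpha_j}/\lfloor\alpha_j\rfloor!\,,\qquad \alpha\in\ZZ[1/p]_{\geq0}^n
\end{equation}
(cf.\ \cite[\S~2]{Dr2}). Since $\varphi(e_\alpha)$ is a non-zero integer multiple of $e_{p\alpha}$, the map $\varphi$ is injective. Further, $\varphi^m(b)\to0$ if $b$ has no $e_0$-term. We put $\BB(R)=\Acris(R)[1/p]$.

Let $H=\operatorname{Spf}\FF_p[[w_1,\dots,w_d]]$ be a connected $p$-divisible group with Frobenius endomorphism $\Fr$. Put
\[
T_H=\varprojlim_{\Fr}H[\Fr^m]=\Spec\FF_p[w^{1/p^\infty}]/(w).
\]
Each of $p$ and $\Fr$ divides a power of the other, so $\varprojlim_{\Fr}H=\varprojlim_pH$. The Dieudonn\'e functor over an elementary ring is fully faithful up to isogeny \cite[Theorem~A]{SW}. Hence, for an elementary $\FF$-algebra $R$, the group $T_H(R)$ is torsion-free and
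\begin{equation}\label{eq:SW}
T_H(R)[1/p]=T_pH(R)[1/p]=\bigl(N(H)\otimes_L\BB(R)\bigr)^{\varphi=1}.
\end{equation}

If a ring $\OO$ has a finite $p$-basis $(t_j)$, then $R_\OO:=\OO^{\pf}\otimes_\OO\OO^{\pf}$ is elementary, with $w_j^{1/p^m}=1\otimes t_j^{1/p^m}-t_j^{1/p^m}\otimes1$. We put $\BB_\OO=\BB(R_\OO)$. A field $K$ is \emph{admissible} if it is separably closed and $\imp K:=\log_p[K:K^p]$ is finite. Then $K^{\pf}=\overline K$, and $K^{p^\infty}:=\bigcap_mK^{p^m}$ is algebraically closed.

Let $G$ be a $p$-divisible group over an admissible field $K$, and put $N=N(G)$. Let $s,s':\overline K\to R$ be homomorphisms to an elementary ring which agree on $K$. Each of them identifies the rational dual Dieudonn\'e module of $G_R$ with $N\otimes_L\BB(R)$. Comparing the two gives a $\varphi$-invariant matrix $c(s,s')\in\GL(N)(\BB(R))$, and
\[
c(s,s')\,c(s',s'')=c(s,s'').
\]
The universal case is the \emph{period matrix} $c\in\GL(N)(\BB_K)$.

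We have $c-1\in(\End N)_{<0}\otimes\BB_K$. Indeed, the entries of $c-1$ have no $e_0$-term. In a suitable basis, a coordinate $b$ of slope $\mu$ satisfies $b=p^{a\mu}\varphi^a(b)$ for some $a\geq1$. If $\mu\geq0$, iteration gives $b=0$.

Let $\uu_K(G)\subset(\End N)_{<0}$ be the smallest Lie subalgebra over $L$ with $\log c\in\uu_K(G)\otimes\BB_K$. It is a subisocrystal because $c$ is $\varphi$-invariant, and its slopes lie in $[-1,0)$. We put
\[
U_K(G)=\exp\uu_K(G),\qquad u_K(G)=\deg\uu_K(G).
\]
The algebra $\uu_K(G\times G')\subset\uu_K(G)\times\uu_K(G')$ maps onto both factors, and its elements commute with all homomorphisms $G\to G'$ over $K$.

For an admissible extension $K'/K$, we have $\uu_{K'}(G)\subset\uu_K(G)$. Equality holds if $K'/K$ is separable or finite, since $\BB_K\to\BB_{K'}$ is then injective. In the separable case, a $p$-basis of $K$ extends to one of $K'$. In the finite case, a power of $\varphi$ on $\BB_K$ factors through $\BB_{K'}$.

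\subsection{Specialization}\label{sect:models}

A \emph{model} consists of a smooth $\FF_p$-domain $\OO$ with a $p$-basis and a $p$-divisible group $G$ over $\OO$ with constant Newton polygon. Let $\widetilde\OO$ be the ring of a universal pro-finite-\'etale cover. Over $\widetilde\OO^{\pf}$, the group $G$ is isogenous to a constant one \cite[\S\S~1--2]{OZ}. Thus the period matrix is defined in $\GL(N)(\BB_{\widetilde\OO})$.

A homomorphism $y$ from $\OO$ to an admissible field $K$ lifts to $\widetilde\OO$. A lift identifies $N$ with $N(G_y)$ and sends $c$ to the period matrix of $G_y$. If $F$ is the fraction field of $\OO$, then $\BB_{\widetilde\OO}\to\BB_{F^{\sep}}$ is injective by (\ref{eq:basis}). Therefore
\begin{equation}\label{eq:special}
\uu_K(G_y)\subset\uu_{F^{\sep}}(G).
\end{equation}

\begin{Lemma}\label{lem:semicont}
Let $K$ be admissible and let $y_i:\OO\to K$ be homomorphisms indexed by a set $I$ with an ultrafilter. Let $y:\OO\to K^*$ be the induced map to the ultrapower. Then $u_{K^*}(G_y)\leq u_K(G_{y_i})$ for almost all $i$.
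\end{Lemma}

\begin{proof}
Lift the $y_i$ to $\widetilde\OO$, and put $\mathfrak h_i=\uu_K(G_{y_i})\subset\End N$. The subisocrystals of $\End N$ form a finite union of products of Grassmannians over $p$-adic division algebras, which is compact. Hence the $\mathfrak h_i$ converge along the ultrafilter to a Lie subalgebra $\mathfrak h$, with $\deg\mathfrak h=\deg\mathfrak h_i$ for almost all $i$.

Let $\ell$ be a linear form vanishing on $\mathfrak h$, scaled so that $b=\ell(\log c)$ lies in $\Acris(R_{\widetilde\OO})$. It is a limit of forms $\ell_i$ vanishing on $\mathfrak h_i$. Given $m$, we therefore have $y_i(b)\equiv0\bmod p^m$ for almost all $i$. A $p$-basis of $K$ is also one of $K^I$ and of $K^*$. The image of $b$ in $\Acris(R_{K^I})/p^m$ has finitely many non-zero coordinates in the basis (\ref{eq:basis}), and they vanish at almost all $i$. Thus $y(b)\equiv0\bmod p^m$ for every $m$. This proves $\uu_{K^*}(G_y)\subset\mathfrak h$.
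\end{proof}

\subsection{Infinitesimal torsors}

In this subsection, $H$ is a connected $p$-divisible group over $\FF_p$ of dimension $d$, and $T=T_H$. The first lemma is a substitute for Galois theory.

\begin{Lemma}\label{lem:galois}
Let $K\subset K'$ be admissible fields such that $\Spec K'$ is a $T$-torsor over $K$, and put $C'=K'^{p^\infty}$. Let $G$ be a $p$-divisible group over $K$. Then $U'=U_{K'}(G)$ is normal in $U=U_K(G)$. Further, there is a $\varphi$-invariant point $\rho$ of $U/U'$ with values in $\BB(C'\otimes\OO(T))$ such that
\[
c(s,s')\bmod U'=\rho(s|_{C'},h)
\]
whenever $s'|_{K'}$ is the translate of $s|_{K'}$ by $h\in T(R)$.
\end{Lemma}

\begin{proof}
Since $U/U'$ is affine, there is a finite-dimensional $\varphi$-stable subrepresentation $V\subset\OO(U)$ such that $U'$ is the pointwise stabilizer of $V^{U'}$. Call $z\in V\otimes_LW(\overline K)[1/p]$ \emph{horizontal} if $c(s,s')s'(z)=s(z)$ whenever $s$ and $s'$ agree on $K'$.

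We first show that the horizontal vectors form $V^{U'}\otimes_LW(C')[1/p]$. For the trivial representation, this is the equality $H^0_{\mathrm{cris}}(K')=W(C')$ \cite[\S\S~2.4, 2.8]{Dr1}. Consider a shortest linear relation among horizontal vectors, with one coefficient equal to $1$. Applying $s$ and $s'$ and subtracting shows that its coefficients lie in $W(C')[1/p]$. So the horizontal vectors form a finite-dimensional $\varphi$-stable space over $W(C')[1/p]$. By the Dieudonn\'e--Manin theorem, it is spanned by vectors of $V$. Such a vector is horizontal exactly when $U'$ fixes it.

The field $\overline K$ is obtained from $K'$ by freely adjoining all $p$-power roots of a $p$-basis, and Frobenius is surjective on $\overline K\otimes\OO(T)$. Hence the coaction $K'\to K'\otimes\OO(T)$ extends to a ring homomorphism $\overline K\to\overline K\otimes\OO(T)$. It defines a point $sh:\overline K\to R$ for every $s$ and $h$.

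Let $v\in V^{U'}$ and put $z(s,h)=c(s,sh)v$. If $s$ and $s'$ agree on $K'$, then so do $sh$ and $s'h$, and therefore
\[
c(s,s')\,z(s',h)=c(s,sh)\,c(sh,s'h)\,v=z(s,h).
\]
Expand the universal $z\in V\otimes\BB(\overline K\otimes\OO(T))$ in the basis (\ref{eq:basis}). The identity says that all coefficients are horizontal. Thus $z\in V^{U'}\otimes\BB(C'\otimes\OO(T))$.

For $s,s',h$ as in the statement, we have $c(s,s')v=c(s,sh)c(sh,s')v=z(s,h)$. So $c$, and hence $U$, preserves $V^{U'}$. The kernel of this action is $U'$, and $c(s,sh)$ acts by the required $\rho$.
\end{proof}

Next, let $K$ be admissible and let $\gamma=(\gamma_m)\in T(R_K)$ be an additive cocycle. By flat descent, $\gamma_m$ defines an $H[\Fr^m]$-torsor $\Spec\mathcal D_m$ over $K$. Let $K_m\subset\overline K$ be its residue field, and put $K_\infty=\bigcup_mK_m$. An admissible extension $K'$ of $K$ contains $K_\infty$ if and only if $\gamma$ vanishes in $T(R_{K'})$. After base change to $\overline K$, one sees that $\mathcal D_{m-1}=K\mathcal D_m^p$. Hence $K_{m-1}=KK_m^p$ and $K_m^{p^m}\subset K$.

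\begin{Lemma}\label{lem:abelian}
Assume that $N(H)$ is simple, that $\gamma\neq0$, and that $K_\infty^{p^\infty}=K^{p^\infty}$. Then $\Spec K_\infty$ is a $T$-torsor over $K_{m_0}$ for some $m_0$, and $\imp K_\infty\leq\imp K-d$.
\end{Lemma}

\begin{proof}
Put $C=K^{p^\infty}$ and $E_m=K_m^{p^m}$. The coordinates of $\gamma_m$ generate $K_m\otimes_KK_m$ over its left factor. Applying $\sigma^m$ to both factors gives a cocycle
\[
\beta_m\in H(E_m\otimes_{K^{p^m}}E_m)\subset H(K\otimes_{K^{p^m}}K).
\]
Since $\Fr\gamma_{m+1}=\gamma_m$, the $\beta_m$ are compatible. They define a $K$-algebra homomorphism from $K[[w]]$ to $\varprojlim_mK\otimes_{K^{p^m}}K$, which is a power series ring over $K$. Its kernel $J$ is prime. Let $J_m$ be the kernel at level $m$. Then $J=\bigcap J_m$, the ideal $J_m$ is defined over $E_m$, and
\begin{equation}\label{eq:Jm}
K[[w]]/J_m\cong K\otimes_{K^{p^m}}E_m .
\end{equation}

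Let $\mathfrak m=(w)$. By Chevalley's lemma, $J+\mathfrak m^n=J_m+\mathfrak m^n$ when $m$ is large in terms of $n$. Thus $J+\mathfrak m^n$ is defined over $E_m\subset K_\infty^{p^m}$ for all large $m$, and hence over $C$. It follows that $J$ is generated by the prime ideal $J_0=J\cap C[[w]]$.

Let $f\in J_0$. Number the three factors of $K\otimes_{K^{p^m}}K\otimes_{K^{p^m}}K$. Since $f$ has coefficients in $C\subset K^{p^m}$, the cocycle identity gives
\[
f\bigl(\beta_m^{13}-_H\beta_m^{12}\bigr)=f\bigl(\beta_m^{23}\bigr)=0 .
\]
So $f(w'-_Hw)$ lies in the ideal generated by $J_m(w)$ and $J_m(w')$ for every $m$, and hence in the ideal generated by $J(w)$ and $J(w')$. Thus $J_0$ defines a reduced formal subgroup of $H_C$. Such a subgroup is smooth, and hence $p$-divisible. It is non-zero because $\gamma\neq0$. Since $N(H)$ is simple, we get $J=0$.

By Chevalley's lemma again, $J_m\subset\mathfrak m^2$ for all $m$ greater than some $m_0$. For these $m$, (\ref{eq:Jm}) shows that $\Omega^1_{K_m/K}$ has dimension $d$, that is, $[K_m:K_{m-1}]=p^d$. Comparing degrees, we see that $\Spec K_m$ is the whole fiber of $\Spec\mathcal D_m$ over the point $\Spec K_{m_0}$. This fiber is an $H[\Fr^{m-m_0}]$-torsor, which proves the first assertion. The map $\Omega^1_{K_{m-1}}\otimes K_m\to\Omega^1_{K_m}$ has rank $\imp K-d$, and passing to the direct limit proves the second.
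\end{proof}

\subsection{An inequality of Ax--Schanuel type}

\begin{Theorem}\label{thm:ax}
Let $K\subset K'$ be admissible fields with $K^{p^\infty}=K'^{p^\infty}$, and assume that $K$ is not perfect. For every $p$-divisible group $G$ over $K$, we have
\[
u_K(G)-u_{K'}(G)<\imp K .
\]
\end{Theorem}

\begin{proof}
Put $C=K^{p^\infty}$. No intermediate field is perfect, since it would lie in $C$. We use induction on $\imp K$, and we may assume $\uu_{K'}\neq\uu_K$.

As $\uu_K$ is nilpotent, $\uu_{K'}+[\uu_K,\uu_K]$ is a proper subisocrystal. Choose a surjection $\chi$ from $\uu_K$ to a simple isocrystal which kills it. The target is $N(H)$ for a connected $p$-divisible group $H$ over $\FF_p$, of dimension $d\geq1$. By (\ref{eq:SW}), a multiple of $\chi(\log c)$ is a cocycle $\gamma\in T_H(R_K)$. It is non-zero by the minimality of $\uu_K$, and it vanishes over $K'$. Thus $K_\infty\subset K'$, and Lemma~\ref{lem:abelian} applies. We claim that
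\begin{equation}\label{eq:drop}
u_K(G)-u_{K_\infty}(G)\leq d .
\end{equation}
Granting this, the induction hypothesis for $K_\infty\subset K'$ gives $u_K-u_{K'}<d+\imp K_\infty\leq\imp K$.

To prove (\ref{eq:drop}), we may replace $K$ by its finite extension $K_{m_0}$. Lemma~\ref{lem:galois} gives a quotient $\mathfrak q=\uu_K/\uu_{K_\infty}$ and a point $\rho$. Here $C'=C\subset K$, so the cocycle identity becomes
\[
\rho(h)\rho(h')=\rho(h+h')=\rho(h')\rho(h).
\]
Write $\log\rho=\sum q_\alpha e_\alpha$ with $q_\alpha\in\mathfrak q\otimes W(C)[1/p]$. Then the $q_\alpha$ commute with one another. Their span is $\varphi$-stable, so it comes from a subisocrystal of $\mathfrak q$. This subisocrystal is an abelian Lie subalgebra, and it equals $\mathfrak q$ by the minimality of $\uu_K$.

Write $\mathfrak q=N(H')$ with $H'$ connected. By (\ref{eq:SW}), $\log\rho$ is a homomorphism from $T_H$ to $T_pH'[1/p]$ over $C$. After multiplication by a power of $p$, it induces $T_pH\to T_pH'$, and hence a homomorphism $H_C\to H'_C$. So the $q_\alpha$ lie in the span of the image of a morphism $N(H)\to\mathfrak q$. This morphism is therefore surjective, and $\deg\mathfrak q\leq d$.
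\end{proof}

\section{Monodromy of abelian varieties with a point}\label{sect:pairs}

In this section, $\Omega$ is an algebraically closed field of infinite transcendence degree over $\FF$, and $C$ denotes an algebraically closed subfield. We describe the monodromy of a pair over $\Omega$ relative to $C$.

\subsection{Supports and modules of points}

Call a subfield of $\Omega$ \emph{small} if it is algebraically closed and of finite transcendence degree over $\FF$. Suppose that $\Aut(\Omega)$ acts on a set, and that an element $o$ is fixed by $\Aut(\Omega/E)$ for some small $E$. By Lemma~\ref{lem:lascar}, there is a least such field. We call it the \emph{support} $E_o$ of $o$.

For a pair $(A,x)$ over $\Omega$, let $\langle x\rangle$ be the functor which assigns to an abelian variety $B$ the subspace $(\Hom(A,B)\otimes\QQ)x$ of $B(\Omega)\otimes\QQ$. We call such a functor $\Gamma$ a \emph{module}. We put $g(\Gamma)=\dim A_x$, and we call the simple isogeny factors of $A_x$ the \emph{simple factors} of $\Gamma$.

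The following facts are restatements of Poincar\'e reducibility. The submodules of $\langle x\rangle$ are the $\langle\phi x\rangle$ with $\phi\in\End A$, and they are direct summands. Modules are closed under sums and intersections, and $g$ is additive. Every module is the direct sum of its isotypic parts. Two generating pairs define the same module if and only if they are isogenous. In particular, $\sigma\Gamma=\Gamma$.

\begin{Lemma}\label{lem:support}
Every module $\Gamma$ is given by a generating pair defined over $E_\Gamma$, and the supports of its submodules lie in $E_\Gamma$. Likewise, every abelian variety is isogenous to one defined over the support of its isogeny class.
\end{Lemma}

\begin{proof}
Let a generating pair $\xx$ for $\Gamma$ be the generic member of a family over an $E_\Gamma$-variety $Y$. Choose $\tau\in\Aut(\Omega/E_\Gamma)$ moving the function field of $Y$ to an algebraically independent copy. Then $\xx$ and $\tau\xx$ are isogenous. Spread out the isogeny over a generically finite cover of an open subset of $Y\times Y$, and restrict it to $Y\times\{y\}$ for a general $y\in Y(E_\Gamma)$. This shows that $\xx$ is isogenous to the fiber at $y$. The same argument works for abelian varieties. The assertion on submodules follows because the endomorphisms of an abelian variety are defined over any algebraically closed field of definition.
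\end{proof}

In particular, $E_{\Gamma+\Gamma'}$ is the algebraic closure of $E_\Gamma E_{\Gamma'}$. Let $\Gamma_C$ be the largest submodule of $\Gamma$ with support in $C$, and put
\[
g(\Gamma/C)=g(\Gamma)-g(\Gamma_C).
\]
A point $x$ is special with respect to $\Omega/C$ exactly when $g(\langle x\rangle/C)=0$.

\subsection{Absolute monodromy}

A pair $\xx=(A,x)$ defines the $p$-divisible group $G_\xx$ of the $1$-motive $[\ZZ\to A]$, an extension of $\QQ_p/\ZZ_p$ by $A[p^\infty]$. Choose a field of definition $F$ which is finitely generated over $C$, and put
\[
\uu(\xx/C)=\uu_{F^{\sep}}(G_\xx)\subset\End N(A)\ltimes N(A),\qquad u(\xx/C)=\deg\uu(\xx/C).
\]
This does not depend on $F$, since a finitely generated extension becomes separable after a finite purely inseparable extension of the base. It depends only on the isogeny class of $\xx$. We define $\uu(A/C)$ and $u(A/C)$ in the same way, and we omit $C$ when $C=\FF$.

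A subisocrystal of $\uu(A)$ is \emph{invariant} if it is stable under $\Aut(\Omega/F)$ for some field of definition $F$ finitely generated over $\FF_p$.

\begin{Proposition}\label{prop:absolute}
\textup{(1)} The space $\uu(A)$ is a finite direct sum $\bigoplus_f\uu_f$ of minimal invariant subspaces, and every invariant subspace is a sum of some of the $\uu_f$.

\textup{(2)} We have $N(A_x)_{<0}\subset\uu(\xx)$.
\end{Proposition}

\begin{proof}
Spread out $\xx$ to a model $Y=\Spec\OO$ with function field $F$. We may assume that $Y$ is geometrically connected over a finite field and has a rational point. Let $\mathcal N_A\subset\mathcal N$ be the dual Dieudonn\'e $F$-isocrystals of $A[p^\infty]\subset G_\xx$. We use the following results, valid for $Y$ small enough.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item The $F$-isocrystal $\mathcal N$ is overconvergent, and $\mathcal N_A$ is semisimple as an overconvergent $F$-isocrystal \cite[\S\S~3--4]{Am}.
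\item We have $\End\mathcal N_A=\End_F(A)\otimes\QQ_p$ \cite[Theorem~2.6]{dJ}, and the Kummer map $A(F)\otimes\QQ_p\to\operatorname{Ext}^1(\mathbf 1,\mathcal N_A)$ is injective \cite[\S\S~2--3]{Am}.
\item For an overconvergent $F$-isocrystal with constant slopes, the monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in the monodromy group of the underlying overconvergent isocrystal \cite[Theorem~1.1.1]{DA}.
\end{enumerate}

Let $\mathcal G\subset\GL(N)$ be the overconvergent monodromy group of $\mathcal N$ at the rational point. Its Lie algebra $\mathfrak g$ is a subisocrystal of $\End N$. By (c), the convergent monodromy group has Lie algebra $\mathfrak g_{\leq0}$. We first show that
\begin{equation}\label{eq:parabolic}
\uu(\xx)=\mathfrak g_{<0}
\end{equation}
(cf.\ \cite{DvH}). Put $U=\exp\uu(\xx)$, and let $V$ be a tensor construction on $N$. By \'etale descent and Drinfeld's description of isocrystals as descent data over $\BB_\OO$ \cite[\S~1.3]{Dr1}, the fibers of sub-$F$-isocrystals are exactly the subisocrystals of $V$ stable under $U$ and $\Aut(\widetilde\OO/\OO)$.

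The ideal of $\mathcal G$ is $\varphi$-stable. So Chevalley's construction presents $\mathcal G$ as the stabilizer of such a fiber, and $U\subset\mathcal G$. Conversely, each isoclinic part of $V^U$ is such a fiber, and is therefore stable under $\mathfrak g_{\leq0}$. Since $\mathfrak g_{<0}$ lowers slopes, it kills $V^U$. A unipotent subgroup of $\GL(N)$ is determined by its invariant tensors, so (\ref{eq:parabolic}) follows. In the same way, $\uu(A)=\mathfrak a_{<0}$, where $\mathfrak a$ is the Lie algebra of the overconvergent monodromy group of $\mathcal N_A$.

(1) By (a), this group is reductive. Hence $\mathfrak a_0$ is a Levi subalgebra, and $\mathfrak a_{<0}$ is a sum of root spaces over $\overline L$. Thus $\mathfrak a_{<0}$ is a semisimple $\mathfrak a_0$-module without multiplicities. Given finitely many invariant subspaces, we may choose $Y$ so that they are stable under $\Aut(\widetilde\OO/\OO)$. They then define sub-$F$-isocrystals of the graded object of the slope filtration of $\mathcal{E}nd(\mathcal N_A)$, so they are $\mathfrak a_0$-stable. Their $\mathfrak a_0$-stable complements are unique, and hence invariant. Therefore the lattice of invariant subspaces is distributive, complemented and of finite length. This is (1).

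(2) The kernel of $\mathfrak g\to\mathfrak a$ is the fiber of an overconvergent sub-$F$-isocrystal $\mathcal W\subset\mathcal N_A$. By (a) and (b), $\mathcal W=\ker e$ for an idempotent $e\in\End_F(A)\otimes\QQ_p$. The extension $\mathcal N/\mathcal W$ of $\mathbf 1$ by $e\mathcal N_A$ has reductive monodromy, so it splits if we forget Frobenius. The splittings form a torsor under the finite-dimensional $\QQ_p$-space $H^0(Y,e\mathcal N_A)$. On this space $\varphi-1$ is injective, because $A(F)$ has finite torsion. It is therefore bijective, and some splitting commutes with Frobenius.

By (b), $ex=0$ in $A(F)\otimes\QQ_p$. So $e$ is a $\QQ_p$-linear combination of endomorphisms killing $A_x$. Hence $N(A_x)\subset\mathfrak g$, and (\ref{eq:parabolic}) gives (2).
\end{proof}

We call the $\uu_f$ the \emph{constituents} of $A$, and write $\Sigma(A)$ for the set of them. The projection $\uu(A\times A')\to\uu(A)$ is surjective with invariant kernel. So it maps each constituent either to zero or isomorphically onto a constituent. We identify a constituent of $A$ with a constituent of $A'$ if both are images of the same constituent of $A\times A'$. Considering triple products shows that this is an equivalence relation. With this convention,
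\[
\Sigma(A\times A')=\Sigma(A)\cup\Sigma(A').
\]
The group $\Aut(\Omega)$ acts on the set of all constituents, so each constituent $f$ has a support $E_f$.

\subsection{Relative monodromy}

Given $\xx$ and $C$, choose a field of definition $F$ finitely generated over $\FF$. Enlarging it, we may assume that $F$ is a regular extension of $F_1=F\cap C$ and is linearly disjoint from $C$ over $F_1$. Put $C_1=\overline{F_1}$. Then $\uu(\xx/C)=\uu(\xx/C_1)$, because $FC/FC_1$ is separable. In particular, $\uu(A/C)$ is an invariant subspace of $\uu(A)$.

\begin{Lemma}\label{lem:conjugate}
Let $\tau\in\Aut(\Omega/C_1)$. If $(\eta,\eta')\in\uu(\xx\times\tau\xx)$, then $\eta-\tau^{-1}\eta'\in\uu(\xx/C)$.
\end{Lemma}

\begin{proof}
Put $K=F^{\sep}$, $K_1=F_1^{\sep}$ and $K'=K\otimes_{K_1}C_1=(FC_1)^{\sep}$. Extracting roots of a $p$-basis of $K_1$ makes $C_1/K_1$ and $K'/K$ torsors under $T_H$, where $H$ is a power of $\mu_{p^\infty}$. We have $K'^{p^\infty}=C_1$ and $C_1\otimes\OO(T_H)=R_{K_1}$. By Lemma~\ref{lem:galois}, $\uu(\xx/C)$ is an ideal of $\uu(\xx)$, and modulo this ideal $\log c$ has coefficients in $\BB_{K_1}$.

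The period matrix of $\tau\xx$ is $\tau c$, and $\tau$ fixes $\BB_{K_1}$. So the Lie subalgebra defined by $\eta-\tau^{-1}\eta'\in\uu(\xx/C)$ contains the logarithm of the period matrix of $\xx\times\tau\xx$, after extension of scalars.
\end{proof}

\begin{Proposition}\label{prop:constituent}
If $f\in\Sigma(A)$ and $E_f\not\subset C$, then $\uu_f\subset\uu(A/C)$.
\end{Proposition}

\begin{proof}
Otherwise $\uu(A/C)$ is a sum of constituents other than $f$. Let $\tau\in\Aut(\Omega/C_1)$, and take a non-zero $(\eta,\eta')$ in the constituent $f$ of $A\times\tau A$. Then $0\neq\eta\in\uu_f$, and $\tau^{-1}\eta'$ is zero or lies in the constituent $\tau^{-1}f$ of $A$. Lemma~\ref{lem:conjugate} forces $\tau^{-1}f=f$. Thus $E_f\subset C_1$, a contradiction.
\end{proof}

\begin{Proposition}\label{prop:kummer}
We have $u(\xx/C)=u(A/C)+g(\langle x\rangle/C)$.
\end{Proposition}

\begin{proof}
Put $\Gamma=\langle x\rangle$. Up to isogeny, $\xx=(A_1,x_1)\times(A_2,x_2)\times(A_3,0)$, where the product of the first two pairs is generating, $(A_2,x_2)$ is defined over $C$, and $\langle x_2\rangle=\Gamma_C$. Thus $\dim A_1=g(\Gamma/C)$. The kernel of the surjection $\uu(\xx/C)\to\uu(A/C)$ lies in $N(A_1)_{<0}$, which has degree $\dim A_1$. It remains to show that the kernel is all of this space.

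We may assume that $(A_2,x_2)$ is defined over $F_1$. Choose $\tau\in\Aut(\Omega/C_1)$ with $\overline F\cap\tau\overline F=C_1$. By Lemma~\ref{lem:support}, $\Gamma\cap\tau\Gamma$ has support in $C_1$, so it equals $\Gamma_C$. Hence $\langle x_1\rangle$ meets $\langle x_2\rangle+\tau\Gamma=\tau\Gamma$ trivially. This means that the closure of $\ZZ(x,\tau x)$ contains $A_1\times0$. Proposition~\ref{prop:absolute}(2) gives $N(A_1)_{<0}\times0\subset\uu(\xx\times\tau\xx)$, and Lemma~\ref{lem:conjugate} completes the proof.
\end{proof}

\section{Frobenius scales}\label{sect:scales}

Let $\kappa$ be an algebraically closed field of infinite transcendence degree over $\FF$, and put $K=\kappa(t)^{\sep}$. Fix an ultrafilter on a set $I$, and denote ultrapowers by a star. We apply \S~\ref{sect:pairs} to the fields $\overline K$ and $\Omega=(\overline K)^*$. A pair or a homomorphism over $\Omega$ is the ultraproduct of such objects over $\overline K$, which we mark with a subscript $i$. Statements about them are meant for almost all $i$.

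\subsection{Scales and relations}

Each $\lambda=(\lambda_i)\in\ZZ^*$ defines an automorphism $\sigma^\lambda=(\sigma^{\lambda_i})$ of $\Omega$ which preserves $\kappa^*$. Its action on modules and on algebraically closed subfields depends only on the class of $\lambda$ in the ordered group $\Lambda=\ZZ^*/\ZZ$. Put
\[
\Omega_{\geq\lambda}=\bigcup_{m\in\ZZ}\sigma^{\lambda+m}K^*,\qquad
\Omega_{>\lambda}=\bigcap_{m\in\ZZ}\sigma^{\lambda+m}K^* .
\]
These fields are algebraically closed, and $\Omega_{\geq\mu}\subset\Omega_{>\lambda}$ if $\mu>\lambda$ in $\Lambda$. Every element of $\Omega\setminus\kappa^*$ lies in $\Omega_{\geq\lambda}\setminus\Omega_{>\lambda}$ for a unique $\lambda\in\Lambda$, which we call its \emph{scale}. For an algebraically closed field $E$ with $\kappa^*\subset E\subset\Omega$, we have
\begin{equation}\label{eq:scales}
\td(E/\kappa^*)\geq\sum_{\lambda\in\Lambda}\td\bigl(E\cap\Omega_{\geq\lambda}\,/\,\Omega_{>\lambda}\bigr).
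\end{equation}
So only finitely many scales occur in $E$ if $\td(E/\kappa^*)$ is finite.

A simple abelian variety over $\Omega$ is \emph{constant} if the support of its isogeny class lies in $\kappa^*$. Otherwise its \emph{scale} is the least scale occurring in that support. Applying $\sigma^\lambda$ adds $\lambda$ to the scale.

Let $\Gamma=\langle x\rangle$ with $(A,x)$ generating. The finitely generated ring $\End A$ acts on $A_i$. Let $\Gamma[i]\subset\Gamma$ be the sum of the $\langle\phi x\rangle$, where $\phi\in\End A$ and $\phi x_i$ is special with respect to $\overline K/\kappa$. We define
\[
d(\Gamma)=\td(E_\Gamma/\kappa^*),\qquad r(\Gamma)=g(\Gamma[i]),\qquad r^+(\Gamma)=g(\Gamma)-g(\langle x_i\rangle/\kappa).
\]
Thus $r$ counts the relations satisfied by $x_i$ with coefficients in $\End A$, while $r^+$ counts all relations. We have $r\leq r^+$, and all three functions are invariant under $\sigma^\lambda$.

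For $\Delta\subset\Gamma$ we have $\Delta[i]=\Delta\cap\Gamma[i]$. Hence $r$ is monotone, it is additive on modules with no common simple factor, and
$r(\Gamma+\Delta)+r(\Gamma\cap\Delta)\geq r(\Gamma)+r(\Delta)$.
By Lemma~\ref{lem:support}, $d$ is monotone and satisfies the opposite inequality. So $\delta:=d-r$ satisfies
\begin{equation}\label{eq:submodular}
\delta(\Gamma+\Delta)+\delta(\Gamma\cap\Delta)\leq\delta(\Gamma)+\delta(\Delta).
\end{equation}

We also need to specialize constituents. For an abelian variety $A$ over $\Omega$, choose a model $y:\OO\hookrightarrow\Omega$ such that all constituents are stable under $\Aut(\widetilde\OO/\OO)$. By \S~\ref{sect:models}, each $f\in\Sigma(A)$ gives a subisocrystal $\uu_{f,i}\subset\End N(A_i)$. This construction is compatible with products, and any two models give the same result for almost all $i$. By (\ref{eq:special}),
\[
\uu(A_i/\kappa)\subset\bigoplus_{f\in\Sigma(A)}\uu_{f,i}.
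\]
We write $\eta_f$ for the components of an element $\eta$.

\begin{Lemma}\label{lem:twist}
Let $\eta\in\uu((A\times\sigma^\lambda A)_i/\kappa)$ and $f\in\Sigma(A)$. Then $\eta_f\neq0$ if and only if $\eta_{\sigma^\lambda f}\neq0$.
\end{Lemma}

\begin{proof}
For $\sigma^\lambda A$ we may use the model $\sigma^\lambda\circ y$. So $\uu_{\sigma^\lambda f,i}$ is the transport of $\uu_{f,i}$ by $\sigma^{\lambda_i}$. This transport differs by a power of $\varphi$ from the map induced by the Frobenius quasi-isogeny $A_i\to\sigma^{\lambda_i}A_i$. Hence the quasi-isogeny carries $\uu_{f,i}$ to $\uu_{\sigma^\lambda f,i}$ for every $f$. It also carries the first projection of $\eta$ to the second.
\end{proof}

\subsection{Moving all scales to zero}

For a module $\Gamma$, let $E$ be the algebraic closure of $\kappa^*E_\Gamma$, and let $S_\Gamma\subset\Lambda$ be the finite set of scales occurring in $E$. Let $D_\Gamma\subset\Omega_{\geq0}$ be the compositum of the fields $\sigma^{-\lambda}(E\cap\Omega_{\geq\lambda})$ for $\lambda\in S_\Gamma$.

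\begin{Proposition}\label{prop:graded}
Let $\Gamma\neq0$ be a module whose simple factors are non-constant of scale $0$. Then
\[
\td(D_\Gamma/\Omega_{>0})>r^+(\Gamma).
\]
\end{Proposition}

\begin{proof}
Put $C=\Omega_{>0}$ and write $\Gamma=\langle x\rangle$. Let $\lambda(1)<\dots<\lambda(n)$ represent the elements of $S_\Gamma$. Put $E_j=E\cap\Omega_{\geq\lambda(j)}$ and $E_{n+1}=\kappa^*$. Then $E_1=E$ and $E\cap\Omega_{>\lambda(j)}=E_{j+1}$. Put $\Gamma^{(j)}=\Gamma_{E_j}$, so that $\Gamma^{(1)}=\Gamma$ and $\Gamma^{(n+1)}=0$.

\emph{Step 1.} We choose pairs $\xx^{(j)}=(A^{(j)},x^{(j)})$ over $E_j$, for $j\leq n+1$, with $\langle x^{(j)}\rangle=\Gamma^{(j)}$ and with the following property for $j\leq n$:
\begin{equation}\label{eq:closed}
f\in\Sigma(A^{(j)})\text{ and }E_f\subset E_{j+1}\ \Longrightarrow\ f\in\Sigma(A^{(j+1)}).
\end{equation}
Lemma~\ref{lem:support} gives $\xx^{(1)}$. Suppose that $A^{(j)}$ is defined over a small field $D\subset E_j$. Since $E_{j+1}$ has infinite transcendence degree, there is $\tau\in\Aut(\Omega/D\cap E_{j+1})$ with $\tau D\subset E_{j+1}$. It fixes every $f$ as in (\ref{eq:closed}). So we may take for $\xx^{(j+1)}$ the product of $(\tau A^{(j)},0)$ and a pair over $E_{j+1}$ giving $\Gamma^{(j+1)}$.

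Now put
\[
\xx'=(A',x')=\prod_{j\leq n}\sigma^{-\lambda(j)}\xx^{(j)} .
\]
It is defined over a finitely generated extension $F$ of $C$ whose algebraic closure is that of $D_\Gamma C$. We have $F\neq C$. Subtracting one integer from all the $\lambda(j)$, we may assume $F\subset K^*$. Theorem~\ref{thm:ax} for $F^{\sep}\subset K^*$ and Lemma~\ref{lem:semicont} give
\[
\td(D_\Gamma/C)>u(\xx'/C)-u_{K^*}(G_{\xx'})\geq u(\xx'/C)-u(\xx'_i/\kappa).
\]
By Proposition~\ref{prop:kummer}, the right-hand side is
\begin{equation}\label{eq:two}
\bigl(g(\langle x'\rangle/C)-g(\langle x'_i\rangle/\kappa)\bigr)+\bigl(u(A'/C)-u(A'_i/\kappa)\bigr).
\end{equation}

\emph{Step 2.} We show that the first term of (\ref{eq:two}) is $r^+(\Gamma)$. The simple factors of $\sigma^{-\lambda(j)}\Gamma^{(j)}$ have scale $-\lambda(j)$. So these modules have no simple factor in common, and $\langle x'\rangle$ is their direct sum. The largest submodule of the $j$-th one with support in $C$ is $\sigma^{-\lambda(j)}\Gamma^{(j+1)}$. Hence
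\[
g(\langle x'\rangle/C)=\sum_{j\leq n}\bigl(g(\Gamma^{(j)})-g(\Gamma^{(j+1)})\bigr)=g(\Gamma).
\]
At the index $i$, the twists are ordinary powers of Frobenius, which do not change modules. Thus $\langle x'_i\rangle=\sum_j\langle x^{(j)}_i\rangle=\langle x_i\rangle$, as required.

\emph{Step 3.} We show that the second term of (\ref{eq:two}) is non-negative. Put
\[
A''=A'\times\prod_{j\leq n+1}A^{(j)},\qquad\Sigma'=\{f\in\Sigma(A')\mid E_f\not\subset C\}.
\]
Let $\eta$ be a non-zero element of $\uu(A''_i/\kappa)$. By Lemma~\ref{lem:twist}, $\eta_f\neq0$ for some $j$ and some $f\in\Sigma(A^{(j)})$. Take $j$ as large as possible. Since $A^{(n+1)}_i$ is defined over $\kappa$, we have $\uu(A^{(n+1)}_i/\kappa)=0$, and so $j\leq n$.

By (\ref{eq:closed}), $E_f$ is not contained in $E_{j+1}$. As $E_f\subset E$, it is not contained in $\Omega_{>\lambda(j)}$. Therefore $f'=\sigma^{-\lambda(j)}f$ belongs to $\Sigma'$, and $\eta_{f'}\neq0$ by Lemma~\ref{lem:twist}.

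Thus $\uu(A''_i/\kappa)$ injects into $\bigoplus_{f\in\Sigma'}\uu_{f,i}$. All slopes are negative, so
\[
u(A'_i/\kappa)\leq u(A''_i/\kappa)\leq\sum_{f\in\Sigma'}\deg\uu_f\leq u(A'/C),
\]
where the last inequality is Proposition~\ref{prop:constituent}.
\end{proof}

\subsection{The key inequality}

\begin{Theorem}\label{thm:key}
Let $\Gamma\neq0$ be a module with no constant simple factor. Then $d(\Gamma)>r(\Gamma)$. If $\Gamma$ is isotypic, then $d(\Gamma)>r^+(\Gamma)$.
\end{Theorem}

\begin{proof}
If $\Gamma$ is isotypic, we may twist it so that its simple factor has scale $0$. By (\ref{eq:scales}), $d(\Gamma)\geq\td(D_\Gamma/\Omega_{>0})$. So Proposition~\ref{prop:graded} gives the second assertion.

For the first, let $\Gamma$ be a counterexample with $g(\Gamma)$ minimal. Then $\delta(\Gamma)\leq0$, and $\delta\geq0$ on all proper submodules of $\Gamma$. For every module $\Theta$ and every $\lambda$, (\ref{eq:submodular}) therefore gives
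\[
\delta(\Theta+\sigma^\lambda\Gamma)\leq\delta(\Theta)+\delta(\Gamma)-\delta(\Theta\cap\sigma^\lambda\Gamma)\leq\delta(\Theta).
\]
For a finite set $\Phi\subset\Lambda$, write $\Gamma^\Phi=\sum_{\lambda\in\Phi}\sigma^\lambda\Gamma$. By induction on $|\Phi|$, we obtain
\begin{equation}\label{eq:allPhi}
d(\Gamma^\Phi)\leq r(\Gamma^\Phi).
\end{equation}

Write $\Gamma=\bigoplus_{\mu\in M}\Gamma(\mu)$, where $M\subset\Lambda$ is finite and the simple factors of $\Gamma(\mu)$ have scale $\mu$. Put $\Delta=\sum_\mu\sigma^{-\mu}\Gamma(\mu)$. Then $\Delta\subset\Gamma^{-M}$ and $\Gamma\subset\Delta^M$. The simple factors of $\Delta$ have scale $0$, so distinct twists of $\Delta$ have no simple factor in common. Hence $r(\Delta^\Phi)=|\Phi|\,r(\Delta)$ for every $\Phi$. With (\ref{eq:allPhi}), this gives
\begin{equation}\label{eq:upper}
d(\Delta^\Phi)\leq d(\Gamma^{\Phi-M})\leq r(\Gamma^{\Phi-M})\leq|\Phi-M+M|\,r(\Delta).
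\end{equation}

Take $\Phi=\Psi-S_\Delta$ with $\Psi$ finite and non-empty. For each $\mu\in\Psi$, the algebraic closure of $\kappa^*E_{\Delta^\Phi}$ contains the subfield $\sigma^\mu D_\Delta$ of $\Omega_{\geq\mu}$. By Proposition~\ref{prop:graded}, this subfield has transcendence degree at least $r(\Delta)+1$ over $\Omega_{>\mu}$. Now (\ref{eq:scales}) and (\ref{eq:upper}) give
\[
|\Psi|\,\bigl(r(\Delta)+1\bigr)\leq|\Psi-S_\Delta-M+M|\;r(\Delta).
\]
The sets $S_\Delta$ and $M$ generate a free abelian group of finite rank. If $\Psi$ is a large box in this group, the ratio of the two cardinalities is as close to $1$ as we wish. This is a contradiction.
\end{proof}

\section{Application to abelian schemes}\label{sect:application}

We return to the notation of \S~\ref{sect:setting} and deduce the two main theorems from Theorem~\ref{thm:key}.

\subsection{From points to curves}

Let $(t_a)$ be a transcendence basis of $\KK/k$. Take new indeterminates $t$, $(u_a)$ and $v_1,v_2,\dots$ over $\KK$. Let $\kappa$ be the algebraic closure of the field generated over $k$ by all the $u_a$, $t_a-u_at$ and $v_n$. Then $t$ is transcendental over $\kappa$, and $\KK\subset\overline K$ for $K=\kappa(t)^{\sep}$.

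We have $\kappa\cap\KK=k$. Indeed, suppose that $z\in\kappa\cap\KK$ does not lie in $k$. Then $(t_a)$ is a zero of a non-zero polynomial $Q$ over $k(z)$. Since $t$ is transcendental over $\kappa$, the polynomial $Q$ vanishes on the whole line through $(t_a)$ with direction $(u_a)$. So its part of highest degree vanishes at $(u_a)$. This contradicts the independence of the $u_a$ over $\KK$.

Let $I\subset X(\KK)$ be a dense set. Choose an ultrafilter on $I$ containing the intersection of $I$ with every dense open subset of $X$. The tautological point of $X(\KK^*)$ is then generic, and it gives embeddings
\[
\overline{\KK(X)}\subset\KK^*\subset\Omega .
\]
The pair $(A_i,x_i)$ is the fiber of $\mathcal A$ through the point $i$, together with that point. Put $\Gamma=\langle x\rangle$ and $E_0=\overline{\KK(X)}\cap\kappa^*$. Then $k\subset E_0\subset(\KK\cap\kappa)^*=k^*$.

The fields $k^*$ and $\KK$ are linearly disjoint over $k$. Hence every pair defined over $E_0$ comes from a $k$-variety of dimension $e:=\td(E_0/k)\leq\dim X$. Since $\td(\KK/\kappa^*)\leq1$, we also have
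\begin{equation}\label{eq:dimension}
d(\Gamma)\leq1+\td\bigl(\KK(X)/\KK E_0\bigr)=1+\dim X-e .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main1}}

Let $I$ be the set of special points of $X$. These points are also special with respect to $\overline K/\kappa$. Write $\Gamma=\Gamma'\oplus\Gamma''$, where the simple factors of $\Gamma''$ are constant and those of $\Gamma'$ are not. Then $\Gamma''=\langle x\bmod B\rangle$ for an abelian subvariety $B\subset A$ of dimension $g(\Gamma')$.

By Lemma~\ref{lem:support}, $\Gamma''=\langle z\rangle$ for a point $z$ of an abelian variety defined over $\kappa^*$. The point $z_i$ is a special point of an abelian variety over $\kappa$, so it is $\kappa$-rational. Thus $E_{\Gamma''}\subset\kappa^*$, and hence $E_{\Gamma''}\subset E_0$. By Lemma~\ref{lem:support} again, $(A/B,\,x\bmod B)$ comes from a $k$-variety $\widetilde Y$ of dimension $e$.

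If $B=0$, we are done. Otherwise, we have $r(\Gamma')=g(\Gamma')=\dim B$ because the $x_i$ are special. Theorem~\ref{thm:key} and (\ref{eq:dimension}) give
\[
\dim B<d(\Gamma')\leq1+\dim X-\dim\widetilde Y ,
\]
which is the required inequality. \qed

\subsection{Proof of Theorem~\ref{thm:main2}}

Take $k=\FF$. Suppose that the set in (1) or (2) is dense, and take it as $I$.

We check that $\Gamma$ has no constant simple factor. By Lemma~\ref{lem:support}, such a factor would be isogenous to an abelian variety over $E_0\subset\FF^*$. It would then come from an $\FF$-variety, and $A_i$ would have non-trivial $\KK/\FF$-trace for almost all $i$. Each version of the theorem excludes one of these two conclusions.

In case (1), we have $r(\Gamma)\geq\dim X+1$. In case (2), $\Gamma$ is isotypic and $r^+(\Gamma)\geq\dim X+1$. In either case, Theorem~\ref{thm:key} gives $d(\Gamma)\geq\dim X+2$, which contradicts (\ref{eq:dimension}). \qed

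\appendix

\section{Automorphisms and fields of definition}

The following lemma, used to define supports, is a case of a result of Lascar \cite{La}. We include a proof for convenience.

\begin{Lemma}\label{lem:lascar}
Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $\FF$, and let $E_1,E_2$ be small subfields. Then $\Aut(\Omega/E_1)$ and $\Aut(\Omega/E_2)$ generate $\Aut(\Omega/E_1\cap E_2)$.
\end{Lemma}

\begin{proof}
Let $\mathcal H$ be the group they generate, and put $E=E_1\cap E_2$. Choose $\tau\in\mathcal H$ such that $m=\td(\tau E_1/E_1)$ is maximal. Composing $\tau$ with an element of $\Aut(\Omega/E_1)$, we may assume that $D=\tau E_1$ satisfies $\td(D/E_1E_2)=m$.

There is $\theta\in\Aut(\Omega/E_2)$ with $\td(\theta D/E_1E_2)=\td(D/E_2)$. By the maximality of $m$, we get $\td(D/E_2)=m$. So the locus over $\overline{E_1E_2}$ of any finite tuple from $D$ is defined over both $E_1$ and $E_2$, and hence over $E$. Thus $\tau E_1$ is algebraically independent of $E_1$ over $E$.

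The elements of $\Aut(\Omega/E)$ with this property form one double coset of $\Aut(\Omega/E_1)$, since $E_1\otimes_EE_1$ is a domain. Hence they all lie in $\mathcal H$. Given $\alpha\in\Aut(\Omega/E)$, choose $\beta\in\Aut(\Omega/E)$ such that $\beta E_1$ is algebraically independent of $E_1\cdot\alpha E_1$ over $E$. Then $\beta$ and $\beta^{-1}\alpha$ both have the property, so $\alpha\in\mathcal H$.
\end{proof}

\end{document}
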